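\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{ass}{Assumption}
\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cT{{\mathcal T}}
\newcommand\cW{{\mathcal W}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bg{{\mathbf g}}
\newcommand\hW{{\widehat W}}
\newcommand\hE{{\widehat E}}
\newcommand\amb{{\bR^{\bar d}}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\abs}[1]{\lvert{#1}\rvert}

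\begin{document}
\title[Exponential Mixing of Accessible Systems]{Exponential Mixing of Accessible Partially Hyperbolic Systems without Neutral Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $C^2$ volume-preserving partially hyperbolic diffeomorphism which is accessible and centre bunched is mixing, by a theorem of Burns and Wilkinson.
We show that it mixes exponentially unless its centre bundle has a continuous, holonomy-invariant quotient on which all Lyapunov exponents vanish.
In particular it mixes exponentially if its exponents are non-zero.
The centre may have any dimension and exponents of both signs, and no dominated splitting or integrability of the centre is assumed.
The result applies to flows, and the rate is uniform under small random perturbations.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}\label{sec:intro}
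The difficulty in finding the rate of mixing of a chaotic flow comes from the direction which is neither uniformly expanded nor uniformly contracted. For Anosov flows this direction is treated by Dolgopyat's cancellation estimate~\cite{D}, which Liverani~\cite{Li} recast as a bound on a resolvent. Butterley~\cite{Bu} isolated the operator theory which turns such bounds into a decomposition of the transfer operators, one motivation being the study of deterministic and random perturbations in the manner of~\cite{KL}. That scheme starts from a Banach space adapted to the system. Such spaces become hard to find as soon as the time-one map is perturbed, or the flow has further weakly hyperbolic directions. The natural class containing all these systems is the class of partially hyperbolic diffeomorphisms.

In this class the qualitative theory is well developed: accessibility and centre bunching imply that volume is mixing~\cite{BW}. The rate is a long-standing problem, see~\cite{Wi10,TZ}. Exponential mixing is known under various hypotheses when the centre is mostly contracting or mostly expanding~\cite{D00,Ca,AL}, and Tsujii and Zhang~\cite{TZ} proved it near time-one maps of generic volume-preserving Anosov flows in dimension three. For hyperbolic measures it follows from strong recurrence to Pesin blocks~\cite{BCS}, which is more than the non-vanishing of the exponents. Much less is known when the centre carries exponents of both signs. The closest result is due to DeWitt and Dolgopyat~\cite{DD}, who obtain an essential spectral gap for independent random diffeomorphisms which expand every covector on average. Expansion on average for deterministic systems is studied in~\cite{COSY}.

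Here we work under exactly the hypotheses of Burns and Wilkinson for accessible systems and show that there is at most one obstruction to exponential mixing. It is a continuous quotient of the centre bundle, invariant under the derivative and both holonomies, on which all exponents are zero. Thus non-zero exponents imply exponential mixing, whatever the dimension of the centre. Zero exponents are also allowed, provided that the holonomies mix their directions with the others. We do not treat the case in which the obstruction is present. That is the case for Anosov flows, where the cancellation mechanism of~\cite{D} is needed.

No adapted Banach space is used. We insert smoothing operators between the iterates and examine the time at which the frequency of an evolving density is highest. A wave which is present at that time has a covector which grows neither in the past nor in the future. Coming from a smooth function in the past, the wave is coherent along unstable leaves. To be detected by a smooth function in the future, it must also be coherent along stable leaves. We show that, in the absence of a neutral quotient, these requirements are incompatible up to a negative power of the frequency. A renewal argument then gives the rate. Note that we never need large deviation estimates for the Lyapunov exponents themselves.

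Several ingredients are adapted from earlier work. The thin boxes of Section~\ref{sec:geometry} play the role of the juliennes of~\cite{BW}. Measurable holonomy-invariant objects are made continuous by a theorem of Avila, Santamaria and Viana~\cite{ASV}, and H\"older by an argument of Wilkinson~\cite{Wi13}. The large deviation estimate along leaves is of the type found in~\cite{D04}, and the use of a filtration by invariant subbundles recalls~\cite{FK}. The importance of the growth of covectors is clear from~\cite{DD}, and wave packets are used for transfer operators in~\cite{Ts,TZ}.

Section~\ref{sec:results} contains the two theorems, one deterministic and one with noise, and Section~\ref{sec:apps} describes cases in which they apply. The proofs occupy Sections~\ref{sec:geometry}--\ref{sec:rate}.

\section{Results}\label{sec:results}
Let $M$ be a closed connected Riemannian manifold of dimension $d$, let $\mu$ be a smooth probability volume and let $f:M\to M$ be a $C^2$ diffeomorphism preserving $\mu$. The transfer operator $\cL\psi:=\psi\circ f^{-1}$ is unitary on $L^2(\mu)$. Norms and inner products without a subscript refer to this space, and $L^2_0$ is the subspace of functions of mean zero.

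\begin{ass}[Partially hyperbolic, centre bunched]\label{ass:ph}
There is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles and there are continuous functions $\lambda^s,\lambda^u>0$ and $\gamma^-,\gamma^+$ such that, for unit vectors $v^*\in E^*$,
\[
\abs{Dfv^s}<e^{-\lambda^s}<e^{-\gamma^-}<\abs{Dfv^c}<e^{\gamma^+}<e^{\lambda^u}<\abs{Dfv^u},
\]
and such that $\gamma^-+\gamma^+<\min(\lambda^s,\lambda^u)$ at every point.
\end{ass}

\begin{ass}[Accessible]\label{ass:acc}
Any two points are joined by an $su$-path, that is, by finitely many arcs each lying in a strong stable or a strong unstable leaf.
\end{ass}
\noindent
Under these two assumptions $\mu$ is mixing~\cite{BW}, and so its Lyapunov exponents are constants.

We embed $M$ isometrically in some $\amb$ and extend functions and maps to a neighbourhood of $M$ by nearest-point projection. Then $\psi(q+v)$ makes sense for small $v\in\amb$, and $Df(q)$ acts on $\amb$. Let $\pi^*_q:\amb\to E^*(q)$ be orthogonal projection to $T_qM$ followed by the projection given by the splitting. For $x$ on the unstable leaf of $q$, the \emph{unstable holonomy} $H^u_{q,x}:E^c(q)\to E^c(x)$ is
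\begin{equation}\label{eq:hol}
H^u_{q,x}v:=\lim_{m\to\infty}\pi^c_x\,Df^m(f^{-m}x)\,Df^{-m}(q)\,v .
\end{equation}
These are linear isomorphisms which commute with $Df$, compose along leaves and are H\"older in $(q,x)$ on local leaves (see for example~\cite{Sa}).\footnote{Modulo $E^u(x)$, consecutive vectors $Df^m(f^{-m}x)Df^{-m}(q)v$ differ by at most $C\abs v\exp\sum_{j\le m}(\gamma^-+\gamma^+-\lambda^u)(f^{-j}q)$, and their stable components are at most $C\abs v\exp\sum_{j\le m}(\gamma^--\lambda^s)(f^{-j}q)$. They therefore converge to $H^u_{q,x}v$ modulo $E^u(x)$ at an exponential rate.}
The stable holonomy $H^s$ is defined using $f^{-1}$. A subbundle of $E^c$ will be called \emph{invariant} if it is continuous and is preserved by $Df$, $H^u$ and $H^s$.

\begin{ass}[No neutral quotient]\label{ass:neutral}
There is no invariant subbundle $F\subsetneq E^c$ (the zero bundle included) such that all Lyapunov exponents of $Df$ on $E^c/F$ with respect to $\mu$ are zero.
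\end{ass}

\begin{thmm}\label{thm:main}
Let $f$ be a $C^2$ volume-preserving diffeomorphism satisfying Assumptions~\ref{ass:ph}, \ref{ass:acc} and~\ref{ass:neutral}. For every $\theta\in(0,1]$ there are $C,\alpha>0$ such that, for all $\theta$-H\"older functions $\psi,\psi'$ and all $n\ge0$,
\[
\Big|\int\psi\cdot\psi'\circ f^n\,d\mu-\int\psi\,d\mu\int\psi'\,d\mu\Big|
\le Ce^{-\alpha n}\norm{\psi}_{C^\theta}\norm{\psi'}_{C^\theta}.
\]
\end{thmm}

\begin{rem}
Equivalently, Assumption~\ref{ass:neutral} says that no proper invariant subbundle of $E^c$ contains all the central Oseledets spaces with non-zero exponent. It is a condition on the single measure $\mu$. Nothing is required of the other Gibbs $u$-states, or of the sizes and angles of Pesin manifolds.
\end{rem}

\begin{rem}
The rate $\alpha$ is not explicit, since the proof uses compactness and the qualitative mixing of~\cite{BW}. We do not claim that Assumption~\ref{ass:neutral} is necessary. It fails for contact Anosov flows, which do mix exponentially~\cite{Li}.
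\end{rem}

To introduce noise, fix smooth divergence-free vector fields $X=(X_1,\dots,X_p)$ which span every tangent space. For $z\in\bR^p$ let $\Phi_z$ be the time-one map of $z\cdot X$. Fix a smooth even probability density $\omega$ supported in the unit ball of $\bR^p$ and define the smoothing operator of \emph{level} $\ell$ by
\[
S_\ell\psi:=\int\omega(z)\,\psi\circ\Phi_{e^{-\ell}z}\,dz .
\]
Thus $S_\ell\cL$ is the transfer operator of $f$ followed by a random displacement of size~$e^{-\ell}$.

\begin{thmm}\label{thm:noise}
Under the hypotheses of Theorem~\ref{thm:main} there are $C,\alpha,\ell_0>0$ such that, for every $\ell\ge\ell_0$, the spectral radius of $S_\ell\cL$ on $L^2_0$ is at most $e^{-\alpha}$. Moreover, for all $\psi,\psi'$ of mean zero in the Sobolev space $H^1$ and all $n\ge0$,
\begin{equation}\label{eq:noise}
\abs{\langle(S_\ell\cL)^n\psi,\psi'\rangle}\le Ce^{-\alpha n}\norm{\psi}_{H^1}\norm{\psi'}_{H^1}.
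\end{equation}
\end{thmm}
\noindent
Both theorems are deduced in Section~\ref{sec:rate} from the estimate of Section~\ref{sec:high}.

\section{Applications}\label{sec:apps}
In this section $f$ is $C^2$, preserves volume and satisfies Assumptions~\ref{ass:ph} and~\ref{ass:acc}.

\begin{cor}\label{cor:nuh}
If no Lyapunov exponent of $\mu$ is zero, then $f$ is exponentially mixing. The same holds if some central exponent is non-zero and $E^c$ has no invariant subbundle other than $0$ and $E^c$.
\end{cor}
\noindent
In both cases Assumption~\ref{ass:neutral} is immediate. Consequently any result which produces non-zero exponents in this class now produces exponential mixing. Examples are the results of Avila and Viana~\cite{AV} on skew products and of Marin~\cite{Ma} on symplectic diffeomorphisms. In the second case of the corollary zero exponents may be present, so that Pesin theory does not give the Bernoulli property. It now follows from~\cite{DKR}.

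Assumption~\ref{ass:neutral} can also be verified without knowing any exponent. Suppose that, at one point $q$, the holonomies around closed $su$-paths preserve no probability measure on the projective space of $E^c(q)^*$. Then there is no neutral quotient, because the invariance principle of~\cite{ASV}, applied to the dual of such a quotient, would provide an invariant measure.

A flow always has a zero exponent. However the flow direction is an invariant \emph{subbundle} of $E^c$, whereas the obstruction is a \emph{quotient}.

\begin{cor}
Suppose that $f$ is the time-one map of a volume-preserving flow generated by a $C^2$ vector field $Z$, and that zero is a simple Lyapunov exponent of $\mu$. Then the flow is exponentially mixing unless the sum of the Oseledets spaces with non-zero exponent agrees almost everywhere with a continuous hyperplane field which is everywhere transverse to $Z$.
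\end{cor}
\begin{proof}
The field $Z$ lies in $E^c$, and it is preserved by the holonomies since it is Lipschitz and $Df$-invariant. Suppose that $F$ violates Assumption~\ref{ass:neutral}. Almost everywhere $F$ contains the central Oseledets spaces with non-zero exponent, and so equals their sum. Hence $F$ is a hyperplane of $E^c$ transverse to $Z$ at almost every point, and by accessibility at every point. If there is no such $F$ then Theorem~\ref{thm:main} applies, and the fractional part of the time is absorbed in the observable.
\end{proof}

\section{The Geometry of Unstable Leaves}\label{sec:geometry}
In this section only Assumption~\ref{ass:ph} is used. Each statement has a counterpart for $f^{-1}$. We write $d_*=\dim E^*$. The letters $C,c$ denote positive constants which may change from line to line. We may suppose that the rate functions are smooth and that the three bundles are as nearly orthogonal as we wish. Let $\Lambda\ge1$ be large compared with the rate functions and with $\log\norm{Df^{\pm1}}_\infty$. Centre bunching allows us to fix a smooth function $\beta$ with
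\begin{equation}\label{eq:beta}
\max(0,\gamma^-)<\beta<\min(\lambda^s,\lambda^u-\gamma^+).
\end{equation}

Since we shall condition on the noise, we need to allow the dynamics to vary. A \emph{past} is a sequence $\bg=(g_1,g_2,\dots)$ of $\mu$-preserving diffeomorphisms in a small fixed $C^2$ neighbourhood of $f$, all but finitely many being equal to $f$. Put $q_0=q$ and $q_t=g_t^{-1}q_{t-1}$, and for a function $a$ put $a_t=a_t(q)=\sum_{j=1}^ta(q_j)$. Let $\hW$ be the image of the unstable foliation of $f$ under $g_1\circ\dots\circ g_n$, for any large $n$, and let $\hE$ be its tangent bundle. We fix a small $\tau>0$, and then a much smaller $r_0>0$. The open balls of radius $r_0$ about $q$ in the respective leaves are denoted $W^u(q)$ and $\hW(q)$, leaf distance is $d_u$ and leaf volume is $dx$.

We use the following standard consequences of cone invariance and bounded distortion~\cite{HPS,PS}, all uniform in $\bg$. The leaves of $\hW$ are uniformly $C^2$ and tangent to a narrow cone about $E^u$. The rates at $q_t$ govern the action of $g_t$ on narrow cones at all points within $3\tau$ of $q_t$. The conditional measures of $\mu$ on the leaves are proportional to $\varrho(q,x)^2dx$, where $\varrho$ is positive and H\"older on local leaves and $\varrho(q,x)\varrho(x,x')=\varrho(q,x')$. Equivalently,
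\begin{equation}\label{eq:sym}
\int\!\!\int_{\hW(q)}F(q,x)\varrho(q,x)\,dx\,d\mu(q)=\int\!\!\int_{\hW(q)}F(x,q)\varrho(q,x)\,dx\,d\mu(q)
\end{equation}
for every measurable $F\ge0$.

For small $\rho$ let $n(q,\rho)$ be the largest $t$ with $\rho e^{\beta_t}\le\tau$, and define the box
\[
Q(q,\rho):=\{q':\abs{q'_t-q_t}\le\rho e^{\beta_t(q)}\text{ for }0\le t\le n(q,\rho)\}.
\]
It has size $\rho$ in the centre and unstable directions and is thin in the stable direction. The sums $\beta_t$ at $q$ and at $q'\in Q(q,\rho)$ differ by $O(\tau)$ in the relevant range, so that $q\in Q(q',2\rho)$. By a \emph{stable disc} we mean a uniformly $C^2$ disc of dimension $d_s$ and radius $r_0$ tangent to a narrow cone about $E^s$.

\begin{lem}\label{lem:volume}
There are numbers $J(q,\rho)$ such that $\Leb_\Sigma(\Sigma\cap Q(q,\rho))\le CJ(q,\rho)$ for every stable disc $\Sigma$, and $\Leb_\Sigma(\Sigma\cap Q(q,\rho))\ge J(q,\rho)/C$ if $\Sigma$ is centred within $\rho/C$ of $q$. Moreover $J(x,\rho')\asymp J(q,\rho)$ when $\rho'\asymp\rho$ and $x\in Q(q,\rho)\cup\hW(q)$.
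\end{lem}
\begin{proof}
Let $n=n(q,\rho)$ and let $J(q,\rho)$ be the Jacobian of $g_1\circ\dots\circ g_n$ at $q_n$ on the preimage of $E^s(q)$. Backward orbits of the points under consideration stay at geometrically summable distances for $t\le n$, and planes in the stable cone converge exponentially under backward iteration. Hence distortion is bounded, which gives the last statement. It also gives the upper bound, since the $n$-th preimage of $\Sigma\cap Q(q,\rho)$ lies in a ball of radius $C\tau$ in the preimage of $\Sigma$.

For the lower bound, push forward a disc through $q_n$ tangent to the centre-unstable cone, retaining at time $t$ the ball of radius $\frac12\rho e^{\beta_t}$ about $q_t$. This is possible because $\gamma^-<\beta$. The final disc meets $\Sigma$ at a point $q'$. Since $\beta<\lambda^s$, the ball of radius $\tau/C$ about $q'_n$ in the preimage of $\Sigma$ is mapped into $Q(q,\rho)$.
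\end{proof}

Apply the lemma to the stable discs on which $\pi^c_q(q'-q)$ and $\pi^u_q(q'-q)$ are constant. By Fubini, $\mu(Q(q,\rho))\asymp J(q,\rho)\rho^{d-d_s}$ and, for $F\ge0$,
\begin{equation}\label{eq:marginal}
\frac1{\mu(Q(q,\rho))}\int_{Q(q,\rho)}F(\pi^c_q(q'-q))\,d\mu(q')\le C\rho^{-d_c}\int_{v\in E^c(q),\,\abs v\le C\rho}F(v)\,dv.
\end{equation}
Since $q\in Q(q',\rho/2)$ implies $q'\in Q(q,\rho)$, we also have
\begin{equation}\label{eq:average}
\int F\,d\mu\le C\int\frac1{\mu(Q(q,\rho))}\int_{Q(q,\rho)}F(q')\,d\mu(q')\,d\mu(q).
\end{equation}
The unstable foliation is only H\"older, but on each box it behaves as if it were Lipschitz.

\begin{lem}\label{lem:slide}
Let $q'\in Q(q,\rho)$ and $x\in\hW(q)$. There is a point $x'\in\hW(q')$, with $d_u(q',x')\le d_u(q,x)$, such that
\begin{equation}\label{eq:slide}
\abs{(x'_t-x_t)-(q'_t-q_t)}\le\rho e^{\beta_t-\lambda^u_t}\qquad\text{for }0\le t\le n(q,2\rho).
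\end{equation}
In particular $x'\in Q(x,C\rho)$.
\end{lem}
\begin{proof}
Move $x$ away from $q$ at unit speed along a leaf geodesic, and move $x'$ away from $q'$ with velocity $\dot x'$ equal to the orthogonal projection of $\dot x$ to $\hE(x')$. Suppose that, so far, $\abs{x'_t-x_t}\le2\rho e^{\beta_t}$ for all $t\le n=n(q,2\rho)$. Let $\theta_t$ be the distance between the tangent spaces of the preimage leaves at $x_t$ and $x'_t$. Domination gives
\[
\theta_{t-1}\le e^{(\gamma^+-\lambda^u)(q_t)}\theta_t+C\rho e^{\beta_t},
\]
and $\theta_n\le C\rho e^{\beta_n}$ by the definition of $n$. By~\eqref{eq:beta} we conclude that $\theta_t\le C\rho e^{\beta_t}$ for all $t\le n$.

The velocities $\dot x_t$ and $\dot x'_t$ have length at most $e^{-\lambda^u_t}$. Comparing $\dot x'_{t-1}$ with the projection of $\dot x_{t-1}$ to the tangent space at $x'_{t-1}$, we find
\[
\abs{\dot x'_t-\dot x_t}\le e^{-\lambda^u(q_t)}\abs{\dot x'_{t-1}-\dot x_{t-1}}+C\rho e^{\beta_t-\lambda^u_t},
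\qquad\abs{\dot x'_0-\dot x_0}\le C\rho.
\]
As $\beta>0$, it follows that $\abs{\dot x'_t-\dot x_t}\le C\rho e^{\beta_t-\lambda^u_t}$, where $C$ does not depend on $r_0$. Taking $Cr_0<1$ and integrating, we obtain~\eqref{eq:slide} with strict inequality. The supposition therefore persists along the whole path.
\end{proof}

\begin{lem}\label{lem:linear}
There is $\kappa>0$ with the following property for small $\rho$. Suppose that $g_t$ is $\rho^{1/2}$-close to $f$ in $C^2$ for all $t\le(8\Lambda)^{-1}\log(1/\rho)$. Let $x\mapsto\bar x$ be the nearest-point projection from $\hW(q)$ to the local unstable leaf of $f$ through $q$. This map is $\rho^\kappa$-close to the inclusion in $C^1$. Moreover, if $q'\in Q(q,\rho)$ and $v=\pi^c_q(q'-q)$, then for each $x\in\hW(q)$ the point $x+H^u_{q,\bar x}v$ lies within $\rho^{1+\kappa}$ of the local leaf of $\hW$ through $q'$.
\end{lem}
\begin{proof}
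Let $m_1$ be a small multiple of $\log(1/\rho)$. For $m\le m_1$ the map $G_m=g_1\circ\dots\circ g_m$ and its inverse are $e^{Cm}\rho^{1/2}$-close to $f^{\pm m}$ in $C^1$ and have $C^2$ norm at most $e^{Cm}$. The graph transform over $m_1$ steps shows that the two leaves through $q$ are $\rho^{\kappa_1}$-close in $C^1$, for some $\kappa_1\in(0,\frac14)$. Also
\[
q'-q=Df^{m_1}(f^{-m_1}q)(q'_{m_1}-q_{m_1})+O(e^{Cm_1}\rho^{3/2}).
\]
Since $\beta<\lambda^s$, we get $\abs{\pi^s_q(q'-q)}\le\rho^{1+\kappa_1}$ after reducing $\kappa_1$.

Now let $m$ be so small a multiple of $\log(1/\rho)$ that the factors $e^{Cm}$ which occur below are at most $\rho^{-\kappa_1/2}$. Take $x'$ from Lemma~\ref{lem:slide} and apply $DG_m(x_m)$ to~\eqref{eq:slide} with $t=m$. Modulo $\hE(x)$ this map has norm at most $Ce^{\gamma^+_m}$, so by~\eqref{eq:beta} the error becomes $O(\rho e^{-cm})$. Linearise $G_m^{\pm1}$ and replace $G_m$, $x$, $\hE(x)$ by $f^m$, $\bar x$, $E^u(\bar x)$ in the linear maps. We obtain, modulo $E^u(\bar x)$,
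\[
x'-x=Df^m(f^{-m}\bar x)\,Df^{-m}(q)(q'-q)+O(\rho e^{-cm}+e^{Cm}\rho^{1+\kappa_1}).
\]
The stable component of $q'-q$ contributes $O(e^{Cm}\rho^{1+\kappa_1})$, the unstable component $O(\rho e^{\gamma^+_m-\lambda^u_m})$, and the central component $H^u_{q,\bar x}v+O(\rho e^{-cm})$. Thus, for some $\kappa_2>0$,
\[
x+H^u_{q,\bar x}v=x'+u+O(\rho^{1+\kappa_2}),\qquad u\in E^u(\bar x),\quad\abs u\le C\rho.
\]
The lemma follows because $\hE(x')$ is $C\rho^{\kappa_1}$-close to $E^u(\bar x)$.
\end{proof}

\section{The Trapped Covectors}\label{sec:trapped}
From now on all three assumptions are in force. In this section $\bg=(f,f,\dots)$. Let $\Gamma=(E^c)^*$, whose fibres we embed in $\amb$ by $\zeta\mapsto\zeta\circ\pi^c$. The derivative and the holonomies act on covectors by inverse transposes, and $\zeta(t)$ denotes the image of $\zeta$ under $f^t$. By duality, Assumption~\ref{ass:neutral} says that $\Gamma$ has no non-zero invariant subbundle on which all exponents vanish. We say that $\zeta'$ is \emph{$r$-close} to $\zeta$ if their base points are within $r$ and $\abs{\zeta'-\zeta}\le r\abs\zeta$. For an object $y$ over $q$ we write $y^x$ for its image under $H^u_{q,x}$. Our aim is the following.

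\begin{prop}\label{prop:trapped}
There are $\epsilon_1,c_1,C_1>0$ and, for every large integer $T$, Borel sets $B^u,B^s\subset\Gamma\setminus0$ with these properties.
\begin{enumerate}
\item If $\zeta\ne0$ and $\abs{\zeta(t)}\le e^{\epsilon_1T}\abs\zeta$ for all $\abs t<T$, then $\zeta\in B^u\cup B^s$.
\item For every $q$ and $\eta\in\Gamma_q$, the set of $x$ with $d_u(q,x)\le2r_0$ for which $\eta^x(T)$ is $e^{-C_1T}$-close to an element of $B^u$ has leaf volume at most $e^{-c_1T}$.
\item The same holds for $B^s$, with stable leaves, stable holonomy and time $-T$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:holder}
Every invariant subbundle $N$ of $\Gamma$ is H\"older continuous.
\end{lem}
\begin{proof}
We follow the idea of~\cite[Theorem~A, part~II]{Wi13}, regarding $N$ as a map into a Grassmannian of $\amb$. Fix $q^0\in M$. Every injective linear map $H_0:\Gamma_{q^0}\to\amb$ has a closed neighbourhood on which the derivative at $N(q^0)$ of the induced map of Grassmannians varies by less than half of its minimal expansion. Countably many of these neighbourhoods cover all such maps. By accessibility and Baire's theorem there are an open set $O$ and one such neighbourhood with this property: every point of $O$ is reached from $q^0$ by an $su$-path, with a bounded number of legs of bounded length, whose holonomy lies in that neighbourhood. By compactness every point of $M$ is joined to $O$, and hence to $q^0$, by a similarly bounded path.

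Two points at distance $\rho$ can be moved along nearby bounded paths so as to end at distance at most $C\rho^\theta$, with holonomies differing by at most $C\rho^\theta$, for some $\theta>0$. If $N$ is not H\"older we therefore find points $q^n\to q^0$ such that $\xi_n=N(q^n)-N(q^0)$, in a chart, is large compared with every fixed power of $\rho_n=\abs{q^n-q^0}$. Start at any $p_0\in O$. Given $p_i\in O$, take the chosen path from $q^0$ to $p_i$ and let $p_{i+1}$ be the end of a nearby path from $q^n$. Then $\abs{p_{i+1}-p_i}\le C\rho_n^\theta$, while $N(p_{i+1})-N(p_i)$ has a component at least $c\abs{\xi_n}$ in a direction independent of $i$. After $O(1/\abs{\xi_n})$ steps $N$ has changed by a definite amount and the point has moved by $o(1)$. This contradicts continuity.
\end{proof}

Let $Y$ be either $M$, or a closed subset of a fibre product of bundles $\bP(N'/N)$ with $N\subset N'$ invariant, the subset being preserved by $f$ and by the holonomies. We metrise $Y$ by identifying $N'/N$ with an orthogonal complement. An $f$-invariant probability $m$ on $Y$ is a \emph{$u$-state} if the measure on pairs
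\begin{equation}\label{eq:state}
F\mapsto\int\!\!\int_{W^u(q)}F(y,y^x)\varrho(q,x)\,dx\,dm(y)
\end{equation}
is symmetric. Here $q$ is the base point of $y$. We define $s$-states similarly, and call $m$ an \emph{$su$-state} if it is both. Fix a smooth function $\vartheta$ which is positive on $[0,r_0)$ and zero beyond. A \emph{$u$-test function} is a function
\[
\phi(y)=\int_{W^u(q)}a(y,y^x)\,\vartheta(d_u(q,x))\,\varrho(q,x)\,dx
\]
with $a$ real, Lipschitz and antisymmetric. It is H\"older on $Y$. An invariant probability is a $u$-state if and only if it annihilates all $u$-test functions.

\begin{lem}\label{lem:ld}
For every $u$-test function $\phi$ and $\epsilon>0$ there are $C,c>0$ such that, for all $y$ and all $t_0,n\ge0$,
\[
\Leb\Big\{x:d_u(q,x)\le2r_0,\ \sum_{t=t_0}^{t_0+n-1}\phi(f^ty^x)\ge\epsilon n\Big\}\le Ce^{-cn}.
\]
\end{lem}
\begin{proof}
Let $0<s<1$. On the entire leaf of $q$, and for $t\geq t_0$, put
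\[
G_t(x)=\exp\Big(-d_u(q,x)+s\sum_{j=t_0}^{t-1}\phi(f^jy^x)\Big),\qquad I_t=\int G_t(x)\varrho(q,x)^2\,dx.
\]
Leaf volume and $\varrho$ grow polynomially, so $I_{t_0}\le C$. If $d_u(f^tx,f^tx')\le r_0$ then $\abs{\log G_t(x)-\log G_t(x')}\le C(s+e^{-ct})$. The image of $\varrho(q,x)^2dx$ under $f^t$ is a multiple of $\varrho(f^tq,x)^2dx$, and $\varrho(f^tq,x)^2\varrho(x,x')$ is symmetric in $(x,x')$. The antisymmetry of $a$ therefore gives
\[
\Big|\int G_t(x)\,\phi(f^ty^x)\,\varrho(q,x)^2\,dx\Big|\le C(s+e^{-ct})I_t .
\]
Hence $I_{t+1}\le(1+Cs^2+Cse^{-ct})I_t$ and $I_{t_0+n}\le Ce^{Cs^2n}$. Apply Markov's inequality with $s$ small.
\end{proof}

\begin{lem}\label{lem:unique}
Every $su$-state projects to $\mu$.
\end{lem}
\begin{proof}
The projection $\nu$ is an $su$-state on $M$. Let $d_u(q,x)\le r_0/2$ and write $J=J(q,\rho)$. We use the symmetry of~\eqref{eq:state}, or its stable analogue, three times, with $F$ the indicator function of a product of two sets.

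By Lemma~\ref{lem:volume} the local stable leaf of each point of $B(q,\rho/C)$ meets $Q(q,\rho)$ in volume at least $J/C$. Any local stable leaf meets this ball in volume at most $C\rho^{d_s}$. So
\[
J\,\nu(B(q,\rho/C))\le C\rho^{d_s}\nu(Q(q,\rho)).
\]
By Lemma~\ref{lem:slide} the local unstable leaf of each point of $Q(q,\rho)$ meets $Q(x,C\rho)$ in a set containing a leaf ball of radius $\rho$. Any local unstable leaf meets $Q(q,\rho)$ in volume at most $C\rho^{d_u}$. So $\nu(Q(q,\rho))\le C\nu(Q(x,C\rho))$. Finally the upper bound in Lemma~\ref{lem:volume} gives
\[
\rho^{d_s}\nu(Q(x,C\rho))\le CJ\,\nu(B(x,2C\rho)).
\]
Altogether $\nu(B(q,\rho))\le C\nu(B(x,C\rho))$ for all small $\rho$. The same is true for $x$ on the stable leaf of $q$. The set where $\limsup_{\rho\to0}\rho^{-d}\nu(B(q,\rho))$ is finite has full volume and is now seen to be saturated by both foliations. By accessibility it is all of $M$. Hence $\nu\ll\mu$, and $\nu=\mu$ by ergodicity.
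\end{proof}

We use the following case of~\cite[Theorem~D]{ASV}. Under Assumptions~\ref{ass:ph} and~\ref{ass:acc}, consider a continuous bundle over $M$ whose fibre is a compact manifold and which has continuous stable and unstable holonomies. A measurable section which is invariant under each holonomy outside a null set coincides almost everywhere with a continuous section which is invariant under both.

\begin{lem}\label{lem:span}
Let $N\subset N'$ be invariant subbundles of $\Gamma$ and let $m$ be an $su$-state on $\bP(N'/N)$. Then $m$-almost every line lies in an Oseledets space of $N'/N$. If the lines with exponent $\chi$ have positive measure, then $N'/N$ has a non-zero invariant subbundle on which all exponents equal $\chi$.
\end{lem}
\begin{proof}
By Birkhoff's theorem the forward and backward exponents of almost every line coincide, and by Lemma~\ref{lem:unique} its base point is Oseledets regular. This proves the first claim. The forward exponent is preserved by $H^s$ and the backward exponent by $H^u$. So the restriction of $m$ to the lines with exponent $\chi$ is a multiple of an $su$-state. By~\eqref{eq:sym} and~\eqref{eq:state} its conditional measures on the fibres are invariant under each holonomy outside a null set, and they are invariant under $f$. The same is true of the linear span of their supports, which has constant dimension by ergodicity and lies in the Oseledets space of $\chi$. Apply the theorem quoted above to this span.
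\end{proof}

Fix a maximal chain $0=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_k=\Gamma$ of invariant subbundles and put $G_j=N_j/N_{j-1}$. By Lemma~\ref{lem:span} and maximality,
\begin{equation}\label{eq:single}
\text{if $\bP(G_j)$ carries an $su$-state, then $G_j$ has a single exponent $\chi_j$.}
\end{equation}
Let $Y_i$ be the space of tuples $(y_1,\dots,y_i)$ over a common base point, where $y_j$ is a line in $\Gamma/N_{j-1}$ and, for $j<i$, the image of $y_j$ in $\Gamma/N_j$ is contained in $y_{j+1}$. Let $e_j$ be the logarithm of the expansion of $y_j$ in one step. This is a continuous function on the compact space $Y_i$. Let $\cM_i$ be the compact set of pairs $(m^-,m^+)$ of invariant probabilities on $Y_i$ which are carried by $\{y_i\subset G_i\}$ and satisfy
\begin{equation}\label{eq:pairs}
\int e_i\,dm^+\le\int e_j\,dm^+\le0\le\int e_i\,dm^-\qquad\text{for all }j\le i.
\end{equation}

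\begin{lem}\label{lem:nopair}
No element of $\cM_i$ consists of two $su$-states.
\end{lem}
\begin{proof}
Suppose that $m^\pm$ are $su$-states. By~\eqref{eq:single} the outer terms of~\eqref{eq:pairs} both equal $\chi_i$. Hence $\chi_i=0$ and $\int e_j\,dm^+=0$ for all $j\le i$. We show by downward induction that $y_j$ has exponent zero $m^+$-almost everywhere. This is true for $j=i$; assume it for $j+1$. On the invariant set $\{y_j\not\subset G_j\}$ the line $y_j$ maps onto $y_{j+1}$. There $e_j-e_{j+1}$ is the coboundary of a finite measurable function, so the exponent of $y_j$ is zero. The set $\{y_j\subset G_j\}$ is preserved by $f$ and the holonomies. If it has positive measure then~\eqref{eq:single} shows that on it the exponent is the constant $\chi_j$, and $\int e_j\,dm^+=0$ forces $\chi_j=0$.

For $j=1$ we obtain an $su$-state on $\bP(\Gamma)$ with exponent zero. By Lemma~\ref{lem:span} this contradicts Assumption~\ref{ass:neutral}.
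\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trapped}]
By Lemma~\ref{lem:nopair} and compactness there is $\epsilon_2>0$ such that each $\cM_i$ is covered by finitely many open sets of pairs of probabilities of the form
\begin{equation}\label{eq:cover}
\Big\{\int\phi\,dm^->2\epsilon_2\Big\}\quad\text{or}\quad\Big\{\int\phi\,dm^+>2\epsilon_2\Big\},
\end{equation}
where $\phi$ is a $u$-test function or an $s$-test function on $Y_i$.

Let $\epsilon_3>0$ be small and let $R$ be an integer with $\epsilon_3(R-1)\ge2\Lambda+1$. Put $T_i=\lfloor R^{i-k}(T-1)\rfloor$ for $1\le i\le k+1$, and $\epsilon_1=\frac12\epsilon_3R^{-k}$. Let $\zeta$ be as in (1), with $\abs\zeta=1$, and let $r_j(t)$ be the norm of $\zeta(t)$ in $\Gamma/N_{j-1}$. Then $r_1\ge r_2\ge\dots\ge r_{k+1}=0$ and $r_1(0)=1$. Let $i$ be the largest index such that
\begin{equation}\label{eq:index}
r_i(0)\ge e^{-\epsilon_3T_i}\abs\zeta .
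\end{equation}
The images of $\zeta$ define a point $y\in Y_i$. Let $m^-$ and $m^+$ be the empirical measures of its orbit over the times $[-T_i,0)$ and $[0,T_i)$. Since $r_{i+1}(0)<e^{-\epsilon_3RT_i}$, we have $r_{i+1}(t)/r_i(t)\le e^{-T_i}$ for $\abs t\le T_i$. Thus both measures live near $\{y_i\subset G_i\}$. For $j\le i$ we have
\[
e^{-\epsilon_3T_i}\le r_j(0)\le1,\qquad r_i(\pm T_i)\le r_j(\pm T_i)\le e^{\epsilon_3T_i}.
\]
Therefore the inequalities~\eqref{eq:pairs} hold up to errors $2\epsilon_3$. As $\epsilon_3\to0$ and $T_i\to\infty$, such pairs can accumulate only on $\cM_i$. We may thus fix $\epsilon_3$ so that, for large $T$, the pair lies in one of the sets~\eqref{eq:cover}.

Let $B^u$ be the set of $\zeta\ne0$ for which, for some $i$, condition~\eqref{eq:index} holds and the associated pair lies in one of the sets~\eqref{eq:cover} defined by a $u$-test function. Define $B^s$ in the same way with $s$-test functions. We have proved (1). Take $C_1$ large and suppose that $\zeta'$ is $e^{-C_1T}$-close to $\zeta\in B^u$. By Lemma~\ref{lem:holder} and~\eqref{eq:index} the orbits in $Y_i$ defined by $\zeta$ and $\zeta'$ stay within $e^{-T}$ for $\abs t\le T$. Hence the relevant average for $\zeta'$ exceeds $\epsilon_2$. There are finitely many test functions and time intervals, and each interval has length comparable to $T$. So (2) follows from Lemma~\ref{lem:ld}, and (3) is symmetric.
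\end{proof}

\section{The High Frequency Estimate}\label{sec:high}
Each $S_\ell$ is a self-adjoint contraction of $L^2$ which preserves $L^2_0$. Since $z\mapsto\Phi_z(q)$ is a submersion at $0$, for large $\ell$ it has a smooth kernel at scale $e^{-\ell}$, and
\begin{equation}\label{eq:S}
\norm{S_\ell}_{L^2\to H^1}\le Ce^{\ell},\quad\norm{S_\ell}_{L^2\to C^1}\le Ce^{(d+1)\ell},\quad\norm{1-S_\ell}_{H^1\to L^2}\le Ce^{-\ell}.
\end{equation}
The operators $\cL^{\pm1}$ and $S_\ell\cL^{\pm1}$ have norm at most $e^\Lambda$ on $H^1$.

\begin{prop}\label{prop:high}
There are $\epsilon,c,C,L_0>0$ and an integer $K\ge1$ with the following property. Let $L_0\le L\le L'\le L+1$, let $n_-,n_+\ge1$, and let the levels $\ell(t)$, for $-n_-\le t\le n_+$ and $t\ne0$, satisfy
\[
L_0\le\ell(t)\le L+1+\epsilon\abs t,\qquad K\ell(-n_-)\le n_-,\qquad K\ell(n_+)\le n_+ .
\]
Then the operator
\[
\cT=S_{\ell(n_+)}\cL\cdots S_{\ell(1)}\cL\,(S_{L'}-S_L)\,\cL S_{\ell(-1)}\cdots\cL S_{\ell(-n_-)}
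\]
has norm at most $Ce^{-cL}$ on $L^2$.
\end{prop}

We fix $\epsilon$ with $4\epsilon<\min(\epsilon_1,\lambda^s,\lambda^u)$ and $1/\epsilon$ an integer. We take $L_0$ so large that the maps $\Phi_z\circ f^{\pm1}$ with $\abs z\le e^{-L_0}$ are allowed in pasts for $f^{\pm1}$. We may suppose that $L$ is large. Put
\[
\delta=e^{-L},\qquad\rho=\delta^{1-b},\qquad T=\lfloor b'L\rfloor .
\]
The constant $b$ is small compared with $\kappa$ and with the H\"older exponents of the bundles, the holonomies and $\varrho$. The constant $b'$ is then so small that $e^{C_1T}$, and every factor $e^{CT}$ below, is at most $\delta^{-b/10}$. We write $\kappa'$ for positive exponents which do not depend on $b$ or $b'$.

By~\eqref{eq:S}, applied to $\cT$ or to its adjoint, for every $t\ne0$ we have
\begin{equation}\label{eq:trivial}
\norm\cT\le Ce^{\ell(t)+\Lambda\abs t-L}.
\end{equation}
So there is nothing to prove unless
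\begin{equation}\label{eq:lower}
\ell(t)\ge L-\Lambda\abs t-T\qquad\text{for all }t\ne0,
\end{equation}
and we assume this. In particular $n_\pm\ge L/(2\Lambda+2)$, which is much larger than $T$.

Let $\norm\psi=\norm{\psi'}=1$. Write $\langle\cT\psi,\psi'\rangle=\langle\cA w,w'\rangle$, where
\[
w=\cL^TS_{\ell(-T)}\cL\cdots\cL S_{\ell(-n_-)}\psi,\qquad
w'=\cL^{-T}S_{\ell(T)}\cL^{-1}\cdots\cL^{-1}S_{\ell(n_+)}\psi'
\]
and $\cA$ is the ordered product of the operators $\cL^{-t}S_{\ell(t)}\cL^t$ over $\abs t<T$, with $S_{L'}-S_L$ in the place $t=0$. Note that $\norm w,\norm{w'}\le1$ and $\norm w_{H^1}\le\delta^{-1}e^{CT}$.

Let $\upsilon$ be a smooth real radial function supported in the unit ball of $\bR^d$, with $\int\upsilon^2=1$. For $\zeta\in T^*_qM$ define the wave packet transform
\[
\cW w(q,\zeta)=(2\pi\rho)^{-d/2}\int_{T_qM}w(q+v)\,\upsilon(v/\rho)\,e^{-i\zeta\cdot v}\,dv .
\]
We give $T^*M$ the measure $d\zeta\,d\mu(q)$. By Plancherel's theorem in each fibre,
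\begin{equation}\label{eq:isom}
\langle\cW w_1,\cW w_2\rangle=\langle w_1,w_2\rangle+O(\rho)\norm{w_1}\norm{w_2}.
\end{equation}
Let $\Omega\subset T^*M$ be the set where $\abs\zeta\ge\delta^{-1}e^{-\epsilon T}$ and $\abs{\zeta(t)}\le\delta^{-1}e^{2\epsilon T}$ for all $\abs t<T$.

\begin{lem}\label{lem:symbol}
$\abs{\langle\cA w,w'\rangle}\le2\int_\Omega\abs{\cW w}\abs{\cW w'}+Ce^{-\epsilon T}$.
\end{lem}
\begin{proof}
The function $\cA w$ is a difference of two averages of functions $w\circ\Psi$, where $\Psi$ is a composition of the maps $f^{-t}\circ\Phi_{e^{-\ell(t)}z_t}\circ f^t$ over $\abs t<T$, and $\ell(0)$ is $L'$ or $L$. By~\eqref{eq:lower}, and since $f$ is $C^2$, the map $\Psi$ is $\delta e^{CT}$-close to the identity in $C^1$. Moreover $\Psi(q)=q+V(q)+O(\delta^2e^{CT})$, where
\[
V(q)=\sum_{\abs t<T}e^{-\ell(t)}Df^{-t}(f^tq)\big(z_t\cdot X(f^tq)\big).
\]
In the chart at $q$, and for $\abs v\le\rho$, the map $\Psi$ therefore differs from translation by $V(q)$ by at most $\delta^{2-3b}$, and both maps are $C^1$-close to the identity. Replacing $\Psi$ by this translation changes $\cW(w\circ\Psi)$ by at most $C\delta^{2-3b}\norm w_{H^1}$ in $L^2$. Translating the window $\upsilon(\cdot/\rho)$ costs $C\abs V/\rho$. Hence
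\[
\norm{\cW(w\circ\Psi)-e^{i\zeta\cdot V(q)}\cW w}\le\delta^{b/2}.
\]
Averaging over the $z_t$ gives $\cW\cA w=\sigma\,\cW w+O(\delta^{b/2})$, with
\[
\sigma=\big(\hat\omega(e^{-L'}\zeta\cdot X)-\hat\omega(e^{-L}\zeta\cdot X)\big)\prod_{0<\abs t<T}\hat\omega\big(e^{-\ell(t)}\zeta(t)\cdot X\big).
\]
We have $\abs{\hat\omega(\xi)}\le\min(1,C/\abs\xi)$ and $\abs{1-\hat\omega(\xi)}\le C\abs\xi$, while $\ell(t)\le L+1+\epsilon T$. Thus $\abs\sigma\le2$ everywhere and $\abs\sigma\le Ce^{-\epsilon T}$ outside $\Omega$. Now use~\eqref{eq:isom}.
\end{proof}

For $\zeta\in\Omega$ we have $\abs{\zeta(t)}\le e^{3\epsilon T}\abs\zeta$. The restriction of $\zeta$ to $E^s$ grows exponentially in the future and its restriction to $E^u$ grows exponentially in the past. Both are therefore small compared with $\abs\zeta$, and the restriction $\zeta^c\in\Gamma$ has norm comparable to $\abs\zeta$. By Proposition~\ref{prop:trapped}(1) we have $\Omega=\Omega^u\cup\Omega^s$, where $\Omega^*=\{\zeta\in\Omega:\zeta^c\in B^*\}$.

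\begin{lem}\label{lem:mass}
If $K$ is large then $\norm{1_{\Omega^u}\cW w}\le Ce^{-cT}$ and $\norm{1_{\Omega^s}\cW w'}\le Ce^{-cT}$.
\end{lem}
\begin{proof}
The two statements are exchanged by replacing $f$ with $f^{-1}$, so we prove the first. Let $F$ be supported in $\Omega^u$ with $\norm F=1$. Put $\varphi=\cW^*F$ and $\tilde\varphi=\varphi\circ f^T$, so that $\norm{\tilde\varphi}\le C$. We must bound $\langle\cL^{-T}w,\tilde\varphi\rangle$.

The function $\varphi$ is a superposition of wave packets of radius $\rho$ with covectors in $\Omega^u$. Define
\[
\Theta(p)^2=\delta^{-d}\int_{\abs{q-p}\le\delta^{1-2b}}\abs{F(q,\zeta)}^2\,d\zeta\,d\mu(q).
\]
Fubini and Cauchy--Schwarz give the crude bounds
\begin{equation}\label{eq:crude}
\norm\Theta\le\delta^{-Cb},\qquad\abs{\varphi(p')}+\delta\abs{\nabla\varphi(p')}\le\delta^{-Cb}\Theta(p)\quad\text{if }\abs{p'-p}\le\tfrac12\delta^{1-2b}.
\end{equation}
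Thus moving the argument of $\varphi$ by $e^{CT}\rho^{1+\kappa'}$, or multiplying $\varphi$ by $1+O(\rho^{\kappa'})$, produces an error of at most $\delta^{\kappa'-Cb}\Theta$. Such errors have $L^2$ norm $O(\delta^b)$. By~\eqref{eq:sym} this remains true after integration over local leaves. We call them \emph{negligible}.

\smallskip\noindent\emph{Step 1: averaging along leaves.}
Put $\psi_0=S_{\ell(-n_-)}\psi$ and $n=n_--T$. Expanding the other smoothing operators writes $\cL^{-T}w$ as an average of functions $w_\bg=\psi_0\circ(g_1\circ\dots\circ g_n)^{-1}$, where each $g_t$ has the form $\Phi_z\circ f$. We complete $\bg$ to a past by copies of $f$. It suffices to bound $\langle w_\bg,\tilde\varphi\rangle$ uniformly in $\bg$. By~\eqref{eq:lower} the hypothesis of Lemma~\ref{lem:linear} holds. By~\eqref{eq:S} the oscillation of $w_\bg$ on any $\hW(q)$ is at most $Ce^{(d+1)n_-/K-cn}$, which is $O(e^{-T})$ if $K$ is large. Let
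\[
k(q,x)=\frac{\vartheta(d_u(q,x))\,\varrho(q,x)}{\int_{\hW(x)}\vartheta(d_u(x,x'))\,\varrho(x,x')\,dx'},\qquad
P(q)=\int_{\hW(q)}k(q,x)\,\tilde\varphi(x)\,dx .
\]
Then~\eqref{eq:sym} gives $\langle w_\bg,\tilde\varphi\rangle=\langle w_\bg,P\rangle+O(e^{-T})$. It remains to show that $\norm P\le Ce^{-cT}$.

\smallskip\noindent\emph{Step 2: on a box, $P$ depends only on the central coordinate.}
Fix $q$. Mollify the H\"older family $x\mapsto H^u_{q,\bar x}$ along the leaf at scale $\rho^{1/2}$. This gives linear maps $H_x:E^c(q)\to\amb$ with $\abs{H_x-H^u_{q,\bar x}}\le\rho^{\kappa'}$ and $\abs{\partial_xH_x}\le C\rho^{-1/2}$. Let $q'\in Q(q,\rho)$ and $v=\pi^c_q(q'-q)$. By Lemma~\ref{lem:linear} the point $x+H_xv$ is within $\rho^{1+\kappa'}$ of the local leaf of $q'$. Its nearest-point projection to that leaf depends on $x$ in a $C^1$ manner, with Jacobian $1+O(\rho^{\kappa'})$. Use this map to change variable in the integral defining $P(q')$, and linearise $f^T$. Since $k$ is H\"older, and vanishes at the boundary of the local leaf, we find that up to a negligible error $P(q')$ equals
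\[
P_q(v):=\int_{\hW(q)}k(q,x)\,\varphi(f^Tx+A_xv)\,dx,\qquad A_x:=Df^T(x)H_x .
\]
Let $\upsilon_1$ be a fixed smooth compactly supported radial function equal to $1$ on a sufficiently large ball, and put $\varphi_{q,x}(v)=\upsilon_1(v/\rho)\,\varphi(f^Tx+A_xv)$ for $v\in E^c(q)$. By~\eqref{eq:average}, \eqref{eq:marginal} and Plancherel's theorem on $E^c(q)$,
\begin{equation}\label{eq:plancherel}
\norm P^2\le C\rho^{-d_c}\int\!\!\int_{\Gamma_q}\Big|\int_{\hW(q)}k(q,x)\,\hat\varphi_{q,x}(\eta)\,dx\Big|^2d\eta\,d\mu(q)+O(\delta^{2b}).
\end{equation}

\smallskip\noindent\emph{Step 3: each central frequency occupies a small part of the leaf.}
Let $E_{q,\eta}$ be the set of $x\in\hW(q)$ for which there is $\zeta\in\Omega^u$, based within $\delta^{1-2b}$ of $f^Tx$, such that
\[
\abs{\eta-A_x^*\zeta}\le\delta^{b/2-1}.
\]
As a function of $v$, a packet with covector $\zeta$ has a phase with gradient $A_x^*\zeta+O(\delta^{-3b})$, and an amplitude which is smooth at scale $\rho e^{-CT}$. If $x\notin E_{q,\eta}$, each integration by parts in the integral defining $\hat\varphi_{q,x}(\eta)$ gains a factor $\delta^{b/4}$, and gains decay for large $\eta$. The contribution of such $x$ to~\eqref{eq:plancherel} is therefore $O(\delta)$.

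Suppose that $x\in E_{q,\eta}$. The map $A_x$ is $e^{CT}\rho^{\kappa'}$-close to $Df^T(\bar x)H^u_{q,\bar x}$, which takes values in $E^c$. Also $\abs{\zeta^c}\asymp\abs\zeta\ge\delta^{-1}e^{-\epsilon T}$. It follows that $\eta^{\bar x}(T)$ is $\delta^{b/4}$-close to $\zeta^c\in B^u$. By Proposition~\ref{prop:trapped}(2), $\Leb(E_{q,\eta})\le Ce^{-c_1T}$ for all $q$ and $\eta$. Cauchy--Schwarz in $x$, followed by Plancherel's theorem, gives
\begin{equation}\label{eq:gain}
\norm P^2\le Ce^{-c_1T}\int\!\!\int_{\hW(q)}\rho^{-d_c}\int\abs{\varphi_{q,x}(v)}^2\,dv\,dx\,d\mu(q)+O(\delta^{2b}).
\end{equation}

\smallskip\noindent\emph{Step 4: the remaining integral is bounded.}
Up to a negligible error, we may replace $\varphi(f^Tx+A_xv)$ by $\tilde\varphi(x+\pi^c_xH_xv)$. The maps $\pi^c_xH_x:E^c(q)\to E^c(x)$ are uniformly bi-Lipschitz. Using also~\eqref{eq:sym}, we see that the integral in~\eqref{eq:gain} is at most
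\[
C\rho^{-\bar d}\int_{u\in\amb,\,\abs u\le C\rho}\int\abs{\tilde\varphi(x+\pi^c_xu)}^2\,d\mu(x)\,du+O(\delta^{2b}).
\]
Mollifying $\pi^c$ at scale $\rho^{1/2}$ produces another negligible error. After this is done, for each $u$ the map $x\mapsto x+\pi^c_xu$ induces a diffeomorphism of $M$ which is $C^1$-close to the identity. The expression is therefore at most $C\norm{\tilde\varphi}^2+O(\delta^{2b})\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
By Lemma~\ref{lem:symbol},
\[
\abs{\langle\cT\psi,\psi'\rangle}\le2\norm{1_{\Omega^u}\cW w}\norm{\cW w'}+2\norm{\cW w}\norm{1_{\Omega^s}\cW w'}+Ce^{-\epsilon T}.
\]
By Lemma~\ref{lem:mass} this is at most $Ce^{-cT}$, and $T$ is proportional to $L$.
\end{proof}

\section{The Rate of Mixing}\label{sec:rate}
In this section $\epsilon,c,K,L_0$ are the constants of Proposition~\ref{prop:high}, $K_1=K+1/\epsilon$, and all operators act on $L^2_0$. For a sequence of levels $\ell=(\ell(1),\dots,\ell(n))$ put
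\[
\cK_\ell=S_{\ell(n)}\cL\cdots S_{\ell(1)}\cL .
\]
When $L$ is a large power of two, let $Y_L(n)$ be the supremum of $\norm{\cK_\ell}$ over sequences of length $n$ with values in $[L/2,L]$. Set $Y_L(n)=1$ for $n\le0$. The function $Y_L$ is non-increasing, and is submultiplicative on the positive integers.

We shall lower the levels in the following way. Let $L$ be an integer and let $\ell$ take values in $[L_0,L]$. Let $V$ be a non-empty set of integers in $(K_1L,n-K_1L)$. For $a\ge L_0$ put
\[
\ell_a(t)=\min\big(\ell(t),\,a+\epsilon\dist(t,V)\big).
\]
Pass from $\ell_{a+j}$ to $\ell_{a+j+1}$, for $j=0,1,\dots$, by changing one entry at a time. This writes $\cK_\ell-\cK_{\ell_a}$ as a sum over the pairs $(j,k)$ for which
\[
L_{j,k}:=a+j+\epsilon\dist(k,V)<\ell(k).
\]
In the term $(j,k)$ the smoothing operator at time $k$ is replaced by $S_{L'}-S_{L_{j,k}}$, with $0\le L'-L_{j,k}\le1$. The level at any other time $t$ lies between $\ell_a(t)$ and $\ell(t)$, and is at most $L_{j,k}+1+\epsilon\abs{t-k}$. Moreover $KL<k<n-KL$. Proposition~\ref{prop:high} applies with $n_\pm=KL$, and so
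\begin{equation}\label{eq:term}
\text{the factors with $\abs{t-k}\le KL$ in the term $(j,k)$ have product of norm}\le Ce^{-cL_{j,k}}.
\end{equation}

\begin{lem}\label{lem:start}
For all large $L$ we have $Y_L(3K_1L)\le\frac12$.
\end{lem}
\begin{proof}
Let $V$ consist of two times at distance $n_0$ from each other. By~\eqref{eq:term}, $\norm{\cK_\ell-\cK_{\ell_a}}\le Ce^{-ca}$ with $C$ independent of $n_0$ and $L$. Fix $a$ so that this is at most $\frac18$. Since $f$ is mixing and $S_a$ is compact, we may then fix $n_0$ so that $\norm{S_a\cL^{n_0}S_a}\le\frac18$.

Let $L$ be large, let $\ell$ have length $3K_1L$ and values in $[L/2,L]$, and let $\ell'$ be obtained by changing its two values on $V$ to $a$. Then $\ell'_a=\ell_a$, so $\norm{\cK_\ell}\le\norm{\cK_{\ell'}}+\frac14$. The product $\cK_{\ell'}$ contains a block $S_a\cL\cdots\cL S_a$ of $n_0$ steps whose interior levels are at least $L/2$. By~\eqref{eq:S} this block converges in norm to $S_a\cL^{n_0}S_a$ as $L\to\infty$, uniformly in $\ell$.
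\end{proof}

This gives a rate of order $1/L$. The power saving in Proposition~\ref{prop:high} lets us carry a fixed rate from $L/2$ to $L$.

\begin{lem}\label{lem:renewal}
Let $s=c/8$. There is $\alpha>0$ such that $Y_L(n)\le e^{sL-\alpha n}$ for all $n$ and all large powers of two $L$.
\end{lem}
\begin{proof}
Take $a=L/2$ and let $V$ be the set of all integers in $(K_1L,n-K_1L)$. Then $\ell_a=L/2$ on $V$, and all the intermediate sequences have values in $[L/2,L]$. Using~\eqref{eq:term} and bounding the factors on either side by $Y_L$, we obtain
\[
Y_L(n)\le Y_{L/2}(n-3K_1L)+CLe^{-cL/2}\sum_{0<k<n}Y_L(k-3K_1L)\,Y_L(n-k-3K_1L).
\]
For $n\le3K_1L$ this is trivially true. Put $Z_L(N)=\sum_{n\in\bZ,\,n\le N}e^{\alpha n}Y_L(n)$, where $0<\alpha\le s/(12K_1)$. Then
\begin{equation}\label{eq:Z}
Z_L(N)\le e^{sL/4}Z_{L/2}(\infty)+CLe^{-4sL+sL/2}Z_L(N-1)^2 .
\end{equation}
Suppose that $Z_{L/2}(\infty)\le e^{sL/2}$. Then $Z_L(0)=Z_{L/2}(0)\le e^{sL}$. If $Z_L(N-1)\le e^{sL}$, then~\eqref{eq:Z} gives
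\[
Z_L(N)\le e^{3sL/4}+CLe^{-3sL/2}\le e^{sL},
\]
provided that $L$ exceeds a constant which does not depend on $\alpha$. Hence $Z_L(\infty)\le e^{sL}$.

To begin the induction on $L$, choose a large power of two $L_*$ and put $\alpha=(10K_1L_*)^{-1}$. Lemma~\ref{lem:start} and submultiplicativity give $Z_{L_*}(\infty)\le CL_*\le e^{sL_*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Every large $\ell$ lies in $[L/2,L]$ for some power of two $L$. By Lemma~\ref{lem:renewal}, for all $\ell\ge\ell_0$,
\begin{equation}\label{eq:gap}
\norm{(S_\ell\cL)^n}\le e^{2s\ell-\alpha n}.
\end{equation}
This gives the bound on the spectral radius. For~\eqref{eq:noise} we may take $n$ large. Put $a=\alpha n/(4s)$. If $\ell\le a$ then~\eqref{eq:gap} suffices, so assume that $\ell>a$.

Let $a'=a/(2+2\Lambda K)$ and define $\cK(L)=S_{a'}\cL(S_L\cL)^{n-1}S_{a'}$. By~\eqref{eq:S},
\[
\abs{\langle(S_\ell\cL)^n\psi,\psi'\rangle}\le\big(\norm{\cK(\ell)}+Ce^{-a'}\big)\norm\psi_{H^1}\norm{\psi'}_{H^1}.
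\]
For $a\le L\le L'\le L+1$, the difference $\cK(L')-\cK(L)$ is a sum of $n-1$ terms, the $k$-th having the factor $S_{L'}-S_L$ at time $k$. If $Ka'\le k\le n-Ka'$ then Proposition~\ref{prop:high}, with $n_-=k$ and $n_+=n-k$, bounds this term by $Ce^{-cL}$. Otherwise~\eqref{eq:trivial}, which needs no hypothesis on the levels, bounds it by $Ce^{a'+\Lambda Ka'-L}\le Ce^{-L/2}$. We may suppose that $c\le\frac12$. Summing over $L=a,a+1,\dots$ and using~\eqref{eq:gap} at level $a$, we obtain
\[
\norm{\cK(\ell)}\le\norm{\cK(a)}+Cne^{-ca}\le Ce^{-\alpha n/2}+Cne^{-ca}.
\]
Since $a$ and $a'$ are proportional to $n$, this proves~\eqref{eq:noise} with a smaller $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose that $\psi$ and $\psi'$ have mean zero. Letting $\ell\to\infty$ in~\eqref{eq:noise} gives
\[
\abs{\langle\cL^n\psi,\psi'\rangle}\le Ce^{-\alpha n}\norm\psi_{H^1}\norm{\psi'}_{H^1}
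\]
for functions in $H^1$. If $\psi,\psi'$ are $\theta$-H\"older, apply this to $S_a\psi$ and $S_a\psi'$ with $a=\alpha n/4$. These functions have $H^1$ norm $O(e^{a})$ and differ from $\psi$ and $\psi'$ by $O(e^{-\theta a})$ uniformly.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
J.~F. Alves and X.~Li.
\newblock Gibbs--Markov--Young structures with (stretched) exponential tail for partially hyperbolic attractors.
\newblock {\em Adv. Math.}, 279, 2015.

\bibitem{ASV}
A.~Avila, J.~Santamaria, and M.~Viana.
\newblock Holonomy invariance: rough regularity and applications to Lyapunov exponents.
\newblock {\em Ast\'erisque}, 358:13--74, 2013.

\bibitem{AV}
A.~Avila and M.~Viana.
\newblock Extremal Lyapunov exponents: an invariance principle and applications.
\newblock {\em Invent. Math.}, 181, 2010.

\bibitem{BW}
K.~Burns and A.~Wilkinson.
\newblock On the ergodicity of partially hyperbolic systems.
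\newblock {\em Ann. of Math. (2)}, 171:451--489, 2010.

\bibitem{Bu}
O.~Butterley.
\newblock A note on operator semigroups associated to chaotic flows.
\newblock {\em Ergodic Theory Dynam. Systems}, 36:1396--1408, 2016.

\bibitem{BCS}
J.~Buzzi, S.~Crovisier, and O.~Sarig.
\newblock Strong positive recurrence and exponential mixing for diffeomorphisms.
\newblock Preprint, 2025.

\bibitem{COSY}
P.~D. Carrasco, D.~Obata, R.~Saghin, and J.~Yang.
\newblock Expanding on average diffeomorphisms.
\newblock arXiv:2610.25559, 2026.

\bibitem{Ca}
A.~A. de~Castro~J\'unior.
\newblock Backward inducing and exponential decay of correlations for partially hyperbolic attractors.
\newblock {\em Israel J. Math.}, 130:29--75, 2002.

\bibitem{DD}
J.~DeWitt and D.~Dolgopyat.
\newblock Conservative coexpanding on average diffeomorphisms.
\newblock arXiv:2503.06855, 2025.

\bibitem{D}
D.~Dolgopyat.
\newblock On decay of correlations in Anosov flows.
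\newblock {\em Ann. of Math. (2)}, 147:357--390, 1998.

\bibitem{D00}
D.~Dolgopyat.
\newblock On dynamics of mostly contracting diffeomorphisms.
\newblock {\em Commun. Math. Phys.}, 213:181--201, 2000.

\bibitem{D04}
D.~Dolgopyat.
\newblock Limit theorems for partially hyperbolic systems.
\newblock {\em Trans. Amer. Math. Soc.}, 356:1637--1689, 2004.

\bibitem{DKR}
D.~Dolgopyat, A.~Kanigowski, and F.~Rodriguez~Hertz.
\newblock Exponential mixing implies Bernoulli.
\newblock {\em Ann. of Math. (2)}, 199, 2024.

\bibitem{FK}
H.~Furstenberg and Y.~Kifer.
\newblock Random matrix products and measures on projective spaces.
\newblock {\em Israel J. Math.}, 46:12--32, 1983.

\bibitem{HPS}
M.~Hirsch, C.~Pugh, and M.~Shub.
\newblock {\em Invariant Manifolds}.
\newblock Lecture Notes in Mathematics 583. Springer, 1977.

\bibitem{KL}
G.~Keller and C.~Liverani.
\newblock Stability of the spectrum for transfer operators.
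\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (4)}, 28:141--152, 1999.

\bibitem{Li}
C.~Liverani.
\newblock On contact Anosov flows.
\newblock {\em Ann. of Math. (2)}, 159:1275--1312, 2004.

\bibitem{Ma}
K.~Marin.
\newblock $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms.
\newblock {\em Comment. Math. Helv.}, 91, 2016.

\bibitem{PS}
Ya.~B. Pesin and Ya.~G. Sinai.
\newblock Gibbs measures for partially hyperbolic attractors.
\newblock {\em Ergodic Theory Dynam. Systems}, 2:417--438, 1982.

\bibitem{Sa}
R.~Saghin.
\newblock On invariant holonomies between centers.
\newblock arXiv:2307.01321, 2023.

\bibitem{Ts}
M.~Tsujii.
\newblock Contact Anosov flows and the Fourier--Bros--Iagolnitzer transform.
\newblock {\em Ergodic Theory Dynam. Systems}, 32:2083--2118, 2012.

\bibitem{TZ}
M.~Tsujii and Z.~Zhang.
\newblock Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow.
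\newblock arXiv:2604.18891, 2026.

\bibitem{Wi10}
A.~Wilkinson.
\newblock Conservative partially hyperbolic dynamics.
\newblock In {\em Proceedings of the International Congress of Mathematicians}, Hyderabad, 2010. arXiv:1004.5345.

\bibitem{Wi13}
A.~Wilkinson.
\newblock The cohomological equation for partially hyperbolic diffeomorphisms.
\newblock {\em Ast\'erisque}, 358:75--165, 2013.

\end{thebibliography}
\end{document}
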